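\documentclass[11pt,a4paper]{scrartcl}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage{amsmath,amsthm,amssymb,mathtools,mathrsfs}
\usepackage[paper=a4paper,left=25mm,right=25mm,top=25mm,bottom=35mm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\bP}{\mathbf{P}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\F}{\mathscr{F}}
\newcommand{\calH}{\mathscr{H}}
\newcommand{\calL}{\mathscr{L}}
\newcommand{\calO}{\mathscr{O}}
\newcommand{\calG}{\mathscr{G}}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\Var}{Var}
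\DeclareMathOperator{\dist}{dist}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}
\begin{center}
\begin{huge}
The scaling limits of the Brox diffusion with L\'evy noise are black noises\\
\end{huge}
\vspace{1cm}
\hrule
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\section*{Abstract}
We describe the large scale behavior of one-dimensional SDEs with symmetric $\alpha$-stable noise and a random drift of arbitrary strength. The drift is either a space white noise, with $\alpha\in(7/4,2)$, or a smooth, symmetric, positively associated field with finite range of dependence, with $\alpha\in(3/2,2)$. Under the scaling of the stable process the quenched transition probabilities are tight, and every limit point is a Feller process in a medium that is still random. Its transition probabilities have no atoms but are singular with respect to Lebesgue measure, and the medium is a black noise in the sense of Tsirelson and Vershik. So there is neither localization nor homogenization. For Gaussian drifts the limit is independent of the scaling limit of the potential.
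\vspace{0.5cm}
\hrule
\vspace{1cm}

\section{Introduction}

This paper concerns the behavior for large times of the equation
\begin{equation}\label{eq:sde}
dX_t=V(X_t)\,dt+dL_t,\qquad X_0=x\in\R,
\end{equation}
where $L$ is a symmetric $\alpha$-stable process with $\alpha\in(1,2)$ and the drift $V$ is random, stationary and independent of $L$. The main example is the space white noise $V=\xi=\dot W$, for which $X$ is the \emph{Brox diffusion with L\'evy noise}.

If $L$ is replaced by a Brownian motion, the answer is classical. Brox~\cite{Brox} proved, as Sinai~\cite{Sinai} had done for random walks, that $X_t$ is of order $(\log t)^2$ and that on this scale it is a function of the environment alone: the particle sits at the bottom of a valley of the potential $-W$. The analysis rests on the explicit scale function and speed measure. Once $X$ can jump these formulas are lost, and so is reversibility.

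For stable noise, most of the literature is about giving a meaning to~\eqref{eq:sde}. Distributional drifts in the Young regime were treated in~\cite{ABM,LZ,CdRM}. White noise lies outside of that regime. It was reached by Kremp and Perkowski~\cite{KP}, who used paracontrolled distributions to construct $X$ for periodic $\xi$ and $\alpha>7/4$, and who left its qualitative behavior open. Scaling limits have been obtained for drifts with additional structure, and they are homogenization results: the limit is a stable process for periodic drifts~\cite{Franke,KPhom} and for divergence free random drifts in higher dimensions~\cite{CY}.

For white noise on the line one expects something else. The process $R^{-1}X_{R^\alpha t}$ solves~\eqref{eq:sde} with the drift $R^{\alpha-1}\xi(R\,\cdot)$, which has the law of $R^{\alpha-3/2}\xi$. So for $\alpha>3/2$, large scales correspond to infinitely strong disorder. From a one-loop renormalization group computation, Fogedby~\cite{Fogedby} predicted that the dynamic exponent nevertheless remains equal to $\alpha$, and that the disorder is described by a non-trivial fixed point; see also~\cite{Honkonen}. This computation is a formal expansion around $\alpha=3/2$, and it does not say what kind of object the limit should be. We are not aware of a rigorous construction.

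Here we construct such limits along subsequences, for all $\alpha\in(3/2,2)$ and without any smallness assumption, and we determine their nature. Our main result, Theorem~\ref{thm:main}, applies to the smooth drifts of Definition~\ref{def:admissible}, for example to mollified white noise, and for $\alpha>7/4$ it also applies to white noise itself. It states that the quenched transition probabilities of $R^{-1}X_{R^\alpha t}$ are tight as $R\to\infty$, and that \emph{every} limit point has the following properties.
\begin{enumerate}
\item[1.)] It is a Feller process whose transition probabilities have H\"older continuous distribution functions. So the particle spreads over distances $t^{1/\alpha}$ and is not localized.
\item[2.)] The transition probabilities are still random, so there is no homogenization.
\item[3.)] They are all carried by one set of Lebesgue measure zero.
\item[4.)] The limiting medium is a black noise: it consists of independent pieces attached to disjoint intervals, but it has no additive observables at all. In particular it has no potential.
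\end{enumerate}
For Gaussian drifts we show in addition that the limit is independent of the rescaled Brownian motion $W$, which is the opposite of Brox's theorem. Black noises were discovered by Tsirelson and Vershik~\cite{TV}. Examples arising as scaling limits include the coalescing flow~\cite{Tsirelson}, critical planar percolation~\cite{SS} and the directed landscape~\cite{HP}. We do \emph{not} prove that the limit point is unique or self-similar, and this part of Fogedby's prediction remains open.

Since no perturbative method is available, we work with estimates that hold for \emph{all} drifts, with constants that do not depend on the drift. The basic one says that no drift can carry the particle quickly through an interval in both directions. By symmetry, every interval is then an obstacle for a given direction with probability at least $1/2$. This plays the role that crossing estimates play in percolation, and it gives tightness. To exclude homogenization we show that the stable process is repelling. If the medium were close to it on all scales between $1$ and $R$, then each of the $R$ unit intervals would have an influence of almost $R^{\alpha-2}$ on the scale $R$, whereas the average influence on a bounded observable cannot exceed $R^{-1/2}$. This is where $\alpha>3/2$ enters, and the argument is in the spirit of~\cite{CCFS,AW}. Finally we show that the influence of a small interval is of strictly smaller order than the square root of its length. The reason is that its effect is both bounded and random on every scale, so that it cannot be a sum of many independent contributions. That nonlinearity on all scales destroys additive observables is the mechanism behind the examples in~\cite{TV,Tsirelson}.

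\paragraph{Structure of the paper} Section~\ref{sec:pre} introduces the space in which we take limits and recalls what we need about association and noises. In Section~\ref{sec:barrier} we derive the barrier estimate from the Kolmogorov backward equation and deduce tightness. The main theorem is stated and proved in Section~\ref{sec:main}, and Section~\ref{sec:brox} treats the Brox diffusion. Two auxiliary lemmas are proved in the appendix.

\section{Preliminaries}\label{sec:pre}

We fix $\alpha\in(1,2)$ and normalize the jump measure of $L$ as $\mu(dz)=|z|^{-1-\alpha}dz$. The generator of $L$ is $Af(x)=\int(f(x+z)-f(x)-zf'(x))\mu(dz)$. Unless we say otherwise, constants depend only on $\alpha$. We write $\bP_x,\bE_x$ for the law of a process in a fixed environment, and $\p,\E$ for the law of the environment.

A \emph{drift} is a smooth function $V\colon\R\to\R$ of at most linear growth. For a drift, \eqref{eq:sde} can be solved path by path. The map $x\mapsto X_t$ is an increasing homeomorphism, and $X_t$ is non-decreasing in $V$ and continuous under locally uniform convergence of $V$. The solution is a Feller process whose jump measure has the compensator $dt\,\mu(dz)$. The transition probabilities $P_t$ of any process with these last two properties satisfy, for all $\delta>0$,
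\begin{equation}\label{eq:onejump}
P_t(x,B)\le e^{-t\delta^{-\alpha}}+\delta^{-1-\alpha}e^{t}\rho(B),\qquad \rho(B):=\int_\R\int_0^\infty e^{-s}P_s(z,B)\,ds\,dz .
\end{equation}
Indeed, jumps larger than $\delta$ occur at rate $2\delta^{-\alpha}/\alpha$, and the time and the landing point of the first one have a joint density bounded by $\delta^{-1-\alpha}$.

\begin{definition}
We denote by $\calH$ the set of continuous functions $H\colon(0,\infty)\times\R^2\to[0,1]$ of the form
\[
H_t(x,y)=P_t(x,(y,\infty))=\hat P_t(y,(-\infty,x)),
\]
where $(P_t)$ and $(\hat P_t)$ are the semigroups of conservative Feller processes whose jump measures have the compensator $dt\,\mu(dz)$. We order $\calH$ pointwise and equip it with the metric $d(H,H')=\sum_{k\ge1}2^{-k}\sup_{[1/k,k]\times[-k,k]^2}|H-H'|$. The \emph{dual} of $H$ is $\hat H_t(y,x)=1-H_t(x,y)$, and objects associated to it carry a hat. Shifts and rescalings are defined by
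\[
(\theta_hH)_t(x,y)=H_t(x+h,y+h),\qquad (S_RH)_t(x,y)=H_{R^\alpha t}(Rx,Ry).
\]
\end{definition}

This duality is that of Siegmund~\cite{Siegmund}. For a drift $V$ let $H^V_t(x,y)=\bP^V_x(X_t>y)$, so that $H^0$ corresponds to the stable process.

\begin{lemma}
For every drift $V$ we have $H^V\in\calH$. Its dual is $H^{-V}$, and $S_RH^V=H^{V_R}$ with $V_R=R^{\alpha-1}V(R\,\cdot)$.
\end{lemma}

\begin{proof}
Since $x\mapsto X_s$ is injective, $\rho$ has no atoms. By~\eqref{eq:onejump} neither has $P_t(x,\cdot)$, and thus $H^V$ is continuous. Reversing time shows that the inverse of $x\mapsto X_t$ is the solution map for the drift $-V$ and the noise $(L_{(t-s)-}-L_t)_{s\le t}$, which has the law of $L$. This gives the duality. The last claim is the scaling property of $L$.
\end{proof}

If $H^n\to H$ in $\calH$, then $H^n_t(\cdot,y)\to H_t(\cdot,y)$ uniformly on $\R$, because these are continuous distribution functions. Hence $P^n_tf=\int f'(y)H^n_t(\cdot,y)dy$ converges uniformly to $P_tf$ for $f\in C^1_c$. Strong convergence of Feller semigroups implies convergence in law of the processes~\cite[Theorem~19.25]{Kallenberg}, so that
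\begin{equation}\label{eq:pathconv}
\bP^{H^n}_x\to\bP^H_x\quad\text{weakly on the Skorokhod space, for all }x.
\end{equation}

We will mostly work with the resolvent kernels $T_q=q\int_0^\infty e^{-qt}P_t\,dt$ and with
\[
K_q(x,y)=T_q(x,(y,\infty))=\hat T_q(y,(-\infty,x)).
\]
The function $K_q$ is continuous, non-decreasing in $x$ and non-increasing in $y$. It depends continuously on $H$ and it determines $H$. For $q<p$ the resolvent equation reads
\begin{equation}\label{eq:resolvent}
T_q=U_{q,p}T_p=T_pU_{q,p},\qquad U_{q,p}:=\tfrac qp\operatorname{Id}+(1-\tfrac qp)T_q .
\end{equation}
We write $\tau_Z=\inf\{t\ge0:X_t\in Z\}$.

\begin{lemma}\label{lem:perturb}
Let $H,H'\in\calH$ and $0<q<p$. Then
\begin{equation}\label{eq:perturb}
(K'_q-K_q)(x,y)=\frac pq\iint U_{q,p}(x,dz)\,\hat U'_{q,p}(y,dw)\,(K'_p-K_p)(z,w).
\end{equation}
If $Z$ is closed, if the processes of $H$ and $H'$ stopped at $\tau_Z$ have the same laws, and if the same is true for the duals, then
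\begin{equation}\label{eq:product}
|K'_p-K_p|(z,w)\le u(z)\hat u(w),\qquad u(z)=\bE_z[e^{-p\tau_Z}],\quad \hat u(w)=\hat\bE_w[e^{-p\tau_Z}].
\end{equation}
\end{lemma}

\begin{proof}
By~\eqref{eq:resolvent} we have $U(T'_p-T_p)U'=UT'_q-T_qU'=\frac qp(T'_q-T_q)$. We apply this to $\1_{(y,\infty)}$ and use that $U'\1_{(y,\infty)}=\int\hat U'(y,dw)\1_{(w,\infty)}$ by duality. This gives~\eqref{eq:perturb}. In the second situation, the strong Markov property yields $(K'_p-K_p)(z,w)=\bE_z[e^{-p\tau_Z}(K'_p-K_p)(X_{\tau_Z},w)]$, and the same argument for the duals yields $|K'_p-K_p|(\cdot,w)\le\hat u(w)$.
\end{proof}

A family of real random variables is \emph{associated} if $\Cov(F,G)\ge0$ for all bounded non-decreasing functions $F,G$ of finitely many of them. This property is inherited by non-decreasing functions of the family and by limits in law~\cite{EPW}. We use three further facts.
\begin{enumerate}
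\item[(A1)] A Gaussian family with non-negative covariances is associated~\cite{Pitt}.
\item[(A2)] If a random continuous function $Z$ is associated, then $\Cov(F,G)\ge0$ for all bounded measurable non-decreasing functionals of $Z$~\cite{Lindqvist}. So if $\Phi^+$ is a non-decreasing and $\Phi^-$ a non-increasing bounded probability density, then Strassen's theorem~\cite{Strassen} gives a coupling $Z^-\le Z^+$ of the laws $\Phi^-d\p$ and $\Phi^+d\p$.
\item[(A3)] Two square integrable subfamilies of an associated family are independent if all covariances between them vanish~\cite{Newman}.
\end{enumerate}

\begin{definition}\label{def:admissible}
A random drift $V$ is \emph{admissible with range $\epsilon>0$} if it is stationary and associated, if $-V(-\,\cdot)$ has the law of $V$, and if the restrictions of $V$ to any two sets at distance at least $\epsilon$ are independent.
\end{definition}

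By (A1), $\xi*\phi$ is admissible for $0\le\phi\in C^\infty_c$, and so is $g(\xi*\phi)$ for smooth, odd, non-decreasing and Lipschitz continuous $g$. If $V$ is admissible, then so are $-V$ and $V_R$, the latter with range $\epsilon/R$.

\begin{definition}[\cite{TV,Tsirelson}]
A \emph{noise} is a probability space with a measure preserving flow $(\theta_h)$ and with sub-$\sigma$-fields $(\F_{a,b})_{a<b}$ which together generate the whole $\sigma$-field, such that $\theta_h^{-1}\F_{a,b}=\F_{a+h,b+h}$, and such that $\F_{a,b}$ and $\F_{b,c}$ are independent and generate $\F_{a,c}$. A random variable $Y\in L^2$ is \emph{linear} if $\E[Y|\F_{a,c}]=\E[Y|\F_{a,b}]+\E[Y|\F_{b,c}]$ for all $a<b<c$. The noise is \emph{black} if its $\sigma$-field is not trivial and $0$ is the only linear random variable.
\end{definition}

\section{Barriers and the Kolmogorov backward equation}\label{sec:barrier}

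Our goal in this section is to obtain compactness without any bound on the size of the drift. A large drift can of course move the particle through an interval as fast as we like, but we will see that it can do so only in one direction.

\begin{definition}
An interval $I=[a,b]$ is a \emph{right barrier} for the drift $V$ if for every drift $V'$ that agrees with $V$ on $I$
\begin{equation}\label{eq:barrier}
\bP^{V'}_a\Big(\sup_{s\le t}X_s>b\Big)\le C_0\big(t|I|^{-\alpha}\big)^{1/2},\qquad t>0.
\end{equation}
It is a \emph{left barrier} if the same bound holds for $\bP^{V'}_b(\inf_{s\le t}X_s<a)$.
\end{definition}

These are closed conditions on $V\in C^\infty(\R)$, and they only involve $V|_I$. The constant $C_0$ is fixed by the following result.

\begin{theorem}\label{thm:barrier}
There is $C_0=C_0(\alpha)$ such that for every drift, every compact interval is a right barrier or a left barrier.
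\end{theorem}

\begin{proof}
By scaling and translation we take $I=[-2,2]$. Let $V^1$ and $V^2$ be any two drifts that agree with $V$ on $I$. It suffices to show that $V^1$ satisfies~\eqref{eq:barrier} or $V^2$ satisfies its mirror image.

\textit{Step 1: Confinement.}
Let $\chi\in C^\infty_c((-3/2,3/2),[0,1])$ be equal to $1$ on $[-1,1]$, and let $\tilde V(x)=\chi(x)V(x)-(1-\chi(x))nx$. For large $n$ we have $\tilde V\ge V^1$ on $(-\infty,1]$ and $\tilde V\le V^2$ on $[-1,\infty)$. Write $\calL=A+\tilde V\partial_x$. Fix a smooth, even, convex function $F$ that vanishes on $[-3/2,3/2]$ and has slope $1$ on $[2,\infty)$. Then $AF$ is bounded, so $\calL F(x)\le C-n|x|\1_{|x|\ge2}$. Hence the time averages of the process started in $0$ are tight, and for large $n$ we obtain an invariant probability measure $m$ with $m([-2,2])\ge1/2$. By symmetry we may assume that $m([-2,0])\ge1/4$, and in that case we prove~\eqref{eq:barrier} for $V^1$.

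\textit{Step 2: An energy estimate.}
Let $\zeta\in C^\infty_b$ be positive on $(1,\infty)$ and zero elsewhere, and for $\lambda>0$ let
\[
h_t(x)=1-\bE^{\tilde V}_x\Big[\exp\Big(-\lambda\int_0^t\zeta(X_s)ds\Big)\Big]\in[0,1].
\]
All derivatives of $\tilde V$ are bounded, so $h_t\in C^\infty_b$. On $(-\infty,1]$ it solves the backward equation $\partial_th=\calL h$, with $h_0=0$. Fix $\eta\in C^\infty_c((-3,1),[0,1])$ with $\eta=1$ on $[-2,0]$. We write $\delta_zf(x)=f(x+z)-f(x)$ and $\Gamma(f,g)=\int\delta_zf\,\delta_zg\,\mu(dz)$, so that $\calL(fg)=f\calL g+g\calL f+\Gamma(f,g)$. Then
\[
\partial_t(\eta^2h^2)=\calL(\eta^2h^2)-\tilde Vw-h^2A\eta^2-\Gamma(\eta^2,h^2)-\eta^2\Gamma(h,h),\qquad w:=(\eta^2)'h^2 .
\]
The term $\tilde Vw$ is the dangerous one. But we are in dimension one, so $w=\Psi'$ for a function $\Psi$ that is constant near $\pm\infty$, and $\tilde Vw=\calL\Psi-A\Psi$. By Fubini's theorem
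\[
A\Psi=\int\int_0^z\delta_yw\,dy\,\mu(dz)=\frac1\alpha\int z\,\delta_zw\,\mu(dz).
\]
With $\bar z=|z|\wedge1$ we have $|\delta_zw|\lesssim\eta|\delta_zh|+\bar z$ and $|\delta_z\eta^2|\lesssim\eta\bar z+\bar z^2$, as well as $|\delta_zh^2|\le2|\delta_zh|\le2$. Since $\int|z|\bar z\,\mu(dz)<\infty$, the Cauchy--Schwarz inequality on $\{|z|\le1\}$ gives
\[
|A\Psi|+|h^2A\eta^2|+|\Gamma(\eta^2,h^2)|\lesssim1+\eta\,\Gamma(h,h)^{1/2}.
\]
Therefore $\partial_t(\eta^2h^2)\le\calL(\eta^2h^2-\Psi)+C$, where $C$ depends only on $\alpha$. The function $\eta^2h^2-\Psi$ is smooth and constant near $\pm\infty$, so the first term on the right has integral zero under $m$. We obtain $\int\eta^2h_t^2\,dm\le Ct$.

\textit{Step 3: Conclusion.}
As $\lambda\to\infty$, $h_t(x)$ increases to $\bP^{\tilde V}_x(\sup_{s\le t}X_s>1)$, which is non-decreasing in $x$. Since $m([-2,0])\ge1/4$, we get $\bP^{\tilde V}_{-2}(\sup_{s\le t}X_s>1)^2\le4Ct$. As long as the solution with drift $\tilde V$ stays in $(-\infty,1]$, it dominates the solution with drift $V^1$. This proves~\eqref{eq:barrier}.
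\end{proof}

For a compact interval $J$, let $N_V(J)$ be the smallest $n$ with the following property: among the $n$ equal subintervals of $J$ there are four pairwise disjoint ones, $J_1<J_2<J_3<J_4$, such that $J_1,J_2$ are left barriers and $J_3,J_4$ are right barriers. It only depends on $V|_J$.

\begin{lemma}\label{lem:good}
There is $C_1$ such that the following holds. If $V$ is a drift, $J=[a,b]$ and $N_V(J)\le n$, then for all $t>0$, $x\in\R$ and $q\le|J|^{-\alpha}$
\begin{gather}
\bP_a\Big(\sup_{s\le t}X_s>b\Big)+\bP_b\Big(\inf_{s\le t}X_s<a\Big)\le C_1n^\alpha t|J|^{-\alpha},\label{eq:good1}\\
\int\Big(1+\frac{\dist(z,J)}{|J|}\Big)^{-1-\alpha}T_q(x,dz)\le C_1n^{1+\alpha}\,T_q(x,J).\label{eq:good2}
\end{gather}
If $V$ is admissible with range $\epsilon$, then $\p(N_V(J)>n)\lesssim e^{-cn}$ whenever $n\epsilon\le|J|$.
\end{lemma}

\begin{proof}
We may take $n=N_V(J)$. Let $\ell=|J|/n$. Up to an event of probability $\lesssim t\ell^{-\alpha}$ there is no jump larger than $\ell$ before time $t$. Then a path from $a$ to $(b,\infty)$ is still to the left of $J_4$ when it first passes $J_3$. So the strong Markov property, monotonicity in the starting point and two applications of~\eqref{eq:barrier} bound the first term in~\eqref{eq:good1}. The second term is symmetric.

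Let $J_0$ be an interval of length $\ell$ between $J_2$ and $J_3$, and let $\sigma$ be the exit time from $J$. By~\eqref{eq:barrier} we have $\bE_w\int_0^\sigma e^{-qt}dt\gtrsim\ell^\alpha$ for $w\in J_0$. Different jumps from $J^c$ to $J_0$ start disjoint sojourns in $J$, so the compensation formula gives
\[
T_q(x,J)\gtrsim\ell^\alpha\int_{J^c}\mu(J_0-z)\,T_q(x,dz)\ge\ell^{1+\alpha}\int_{J^c}\big(|J|+\dist(z,J)\big)^{-1-\alpha}T_q(x,dz).
\]
This implies~\eqref{eq:good2}, because there the integral over $J$ equals $T_q(x,J)$.

For admissible $V$, Theorem~\ref{thm:barrier} and the reflection symmetry show that each subinterval is a right barrier with probability at least $1/2$, and likewise a left barrier. If $n\epsilon\le|J|$, then every second subinterval gives an independent trial. We only need two left barriers in the left half of $J$ and two right barriers in the right half.
\end{proof}

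For general $H\in\calH$ we say that $J$ is \emph{$n$-good} if~\eqref{eq:good1} and~\eqref{eq:good2} hold. By~\eqref{eq:pathconv} this is a closed condition on $H$.

\begin{definition}
A \emph{limit medium} is a limit in law, in $C((0,\infty)\times\R^2)$, of a sequence $H^{V_n}$, where the $V_n$ are admissible with ranges tending to $0$. A \emph{medium} is either $H^V$ for an admissible $V$, in which case its range is that of $V$, or a limit medium, in which case its range is $0$.
\end{definition}

\begin{proposition}\label{prop:tight}
A sequence of media whose ranges tend to $0$ is tight, and its limit points are limit media. Every limit medium is almost surely locally H\"older continuous and belongs to $\calH$.
\end{proposition}

\begin{proof}
By a diagonal argument it suffices to consider sequences $H^{V_n}$.

\textit{Step 1: Equicontinuity.}
We show that there is $\gamma>0$ with the following property. Let $k\in\N$, let $m$ be large, and let $V$ be admissible with range $4^{-m}$. Then with probability at least $1-C_k2^{-\gamma m}$, the function $H^V$ varies by at most $C_k2^{-\gamma m}$ between points of $[1/k,k]\times[-k,k]^2$ at distance at most $4^{-m}$. This implies tightness and, by the Borel--Cantelli lemma, the H\"older continuity of the limits.

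For $x\in2^{-m}\mathbb Z\cap[-k-1,k+1]$ consider the intervals $J_j=x+2^{-j}[\frac54,\frac74]$, $j=1,\dots,m$. The events $\{N_V(J_j)>n_0\}$ are independent, and for a suitable constant $n_0$ each has probability at most $1/64$. The probability that at least half of them occur is then at most $2^m64^{-m/2}=4^{-m}$. If $N_V(J_j)\le n_0$, we integrate~\eqref{eq:good2} with $q=1$ over the starting point and find $\rho(B(x,2^{1-j}))\ge(1+c)\rho(B(x,2^{-j}))$. So outside of an event of probability $C_k2^{-m}$ we have for all these $x$
\[
\rho(B(x,2^{-m}))\le(1+c)^{-m/2}\rho([-k-2,k+2]).
\]
By stationarity, $\E[\rho(B)]=\int\E[T_1(0,B-z)]dz=|B|$. Markov's inequality and~\eqref{eq:onejump}, with $\delta$ a small power of $2^{-m}$, now give the claimed bound for increments of size $2^{1-m}$ in $y$. By duality it also holds for such increments in $x$. Finally, outside of an event of probability $C_k2^me^{-cm^2}$, all dyadic intervals of length $2^{-m}$ in $[-k-1,k+1]$ are $m^2$-good. Then $\bP_x(|X_s-x|>2^{1-m})\lesssim m^{2\alpha}2^{(\alpha-2)m}$ for $s\le4^{-m}$ and $|x|\le k$. Together with $H_{t+s}(x,y)=\bE_x[H_t(X_s,y)]$, this controls the increments in time.

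\textit{Step 2: The limit is in $\calH$.}
We may assume that $H^{V_n}\to H$ almost surely. By Lemma~\ref{lem:good}, for $a<b$ and $j\in\N$ we have with probability at least $1-Ce^{-cj}$
\[
H_t(a,b)+1-H_t(b,a)\le C_1j^\alpha t(b-a)^{-\alpha}\quad\text{for all }t>0.
\]
We apply this with one endpoint a fixed integer and $b-a=2^j$. By the Borel--Cantelli lemma and monotonicity, almost surely all the functions $H_t(\cdot,y)$ and $1-H_t(x,\cdot)$ are distribution functions. So $H$ defines probability kernels $P_t$ and $\hat P_t$ that map $C_0$ to $C_0$. Applying the bound to all rational $a<b$ shows that $P_t(x,\cdot)$ and $\hat P_t(x,\cdot)$ tend to $\delta_x$ as $t\to0$. The argument before~\eqref{eq:pathconv} shows that $P^n_t\to P_t$ and $\hat P^n_t\to\hat P_t$ strongly. Hence the limits are Feller semigroups and the processes converge in law. The jumps after any fixed time are Poisson with intensity $dt\,\mu(dz)$ and independent of the past, and this property passes to the limit.
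\end{proof}

\begin{lemma}\label{lem:media}
Let $H$ be a medium with range $\epsilon\ge0$.
\begin{enumerate}
\item[(i)] $H$ is stationary, symmetric under reflection and associated, and $\hat H$ and $S_RH$ are media.
\item[(ii)] If $n\epsilon\le|J|$, then $\p(J\text{ is not $n$-good})\lesssim e^{-cn}$. Moreover,
\begin{equation}\label{eq:displacement}
\Big\|\bP_x\Big(\sup_{s\le t}|X_s-x|>r\Big)\Big\|_{L^2(\p)}\lesssim(t+\epsilon^\alpha)r^{-\alpha},
\end{equation}
and almost surely $T_q(x,J)>0$ for all $q,x$ and all intervals $J$ of positive length.
\item[(iii)] If $\Phi,\Phi'$ are Lipschitz functions of finitely many values of $K_1$, then $\Cov(\Phi,\Phi'\circ\theta_h)=O(|h|^{-\alpha})$ as $|h|\to\infty$. In particular $H$ is ergodic.
\item[(iv)] If $H$ is a deterministic limit medium, then $H=H^0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Claim (i) and the first claim in (ii) hold for $H^V$ and pass to limits in law. We get~\eqref{eq:displacement} from~\eqref{eq:good1} for $[x-r,x]$ and $[x,x+r]$, using $e^{-cr/\epsilon}\lesssim(\epsilon/r)^\alpha$. For limit media, the positivity follows from~\eqref{eq:good2} for small rational intervals. For $H^V$ it holds because the process can jump into the interior of $J$, where it then stays for a positive time.

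For (iii) with $H=H^V$, we replace $K_1$ in $\Phi$ and $\Phi'$ by its analogue for the process killed on leaving $[-|h|/3,|h|/3]$. By~\eqref{eq:displacement} the error is $O(|h|^{-\alpha})$ in $L^2(\p)$, and for $|h|\ge3\epsilon$ the two resulting factors are independent. The bound is uniform in $\epsilon\le1$ and passes to limit media.

In (iv) the process is translation invariant and symmetric, with jump measure $\mu$. So it is $L+\sigma B$ for an independent Brownian motion $B$. Taking $r=\sqrt t\to0$ in~\eqref{eq:displacement} shows that $\sigma=0$.
\end{proof}

\section{Existence and structure of the scaling limits}\label{sec:main}

To formulate our result we have to say which part of a medium belongs to an interval. For $-\infty\le a<b\le\infty$, let $\F_{a,b}$ be the $\sigma$-field on $\calH$ generated by the null sets, by the functionals
\begin{equation}\label{eq:local}
H\mapsto\bE^H_x\Big[\int_0^\infty e^{-qt}f(X_t)\inf_{s\le t}\zeta(X_s)\,dt\Big],\qquad x\in\R,\ q>0,\ f\in C_b,\ \zeta\in C_c((a,b),[0,1]),
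\end{equation}
and by the same functionals of $\hat H$. So $\F_{a,b}$ describes the process and its dual, killed on leaving $(a,b)$. Note that $H^V$ determines $V$, so for admissible $V$ it is deterministic only if $V=0$.

\begin{theorem}\label{thm:main}
Let $\alpha\in(3/2,2)$ and let $H$ be a medium that is not deterministic, for example $H=H^V$ for an admissible drift $V\neq0$. Then $(S_RH)_{R\ge1}$ is tight, and every limit in law $H^*$ along a sequence $R_n\to\infty$ has the following properties.
\begin{enumerate}
\item[1.)] Almost surely, $H^*$ is in $\calH$ and locally H\"older continuous. The quenched law of $(R_n^{-1}X_{R_n^\alpha t})_{t\ge0}$ under $\bP^H_0$ converges in distribution to $\bP^{H^*}_0$.
\item[2.)] $H^*$ is not deterministic.
\item[3.)] Almost surely there is a Lebesgue null set that carries $P^*_t(x,\cdot)$ for all $t>0$ and $x\in\R$.
\item[4.)] Under the law of $H^*$, the $\sigma$-fields $(\F_{a,b})$ and the shifts $(\theta_h)$ form a black noise.
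\end{enumerate}
\end{theorem}

The proof requires some preparation. We begin by showing that no random medium can stay close to $H^0$ on all large scales. Write $\Delta(H)=\E[d(H,H^0)]$ and note that $\Delta(\hat H)=\Delta(H)$.

\begin{lemma}\label{lem:mass}
For every $\delta>0$ there are $\eta>0$ and an integer $M\ge2$ with the following property. Let $H$ be a medium with $\limsup_{R\to\infty}\Delta(S_RH)\le\eta$, let $J$ be an interval of positive length, and let $\Phi$ be a bounded probability density on $\calH$. Then for $R=M^n$ and all large $n$, the event
\[
\inf_{|x|\le R}T_{R^{-\alpha}}(x,J)\ge R^{-1-\delta}
\]
has probability at least $3/4$ under $\Phi\,d\p$.
\end{lemma}

\begin{proof}
Let $D_j=[-M^j,M^j]$ and $q_j=M^{-\alpha j}$. We set $Y_0=\inf_{D_0}T_1(\cdot,J)$ and, for $j\ge1$,
\[
Y_j=\inf_{D_j}T_{q_j}(\cdot,D_{j-1}),\qquad\tilde Y_j=\inf_{2D_j}T_{q_j}(\cdot,\tfrac12D_{j-1}).
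\]
These variables are positive by Lemma~\ref{lem:media}(ii). Let $Z_j=\log_+(2M^{-1-\delta/2}/Y_j)$ and define $\tilde Z_j$ in the same way from $\tilde Y_j$. For $j<n$ we have $T_{q_n}\ge\frac12T_{q_n}T_{q_j}$ by~\eqref{eq:resolvent}, and therefore
\begin{equation}\label{eq:chain}
\inf_{D_n}T_{q_n}(\cdot,J)\ge Y_0\prod_{j=1}^n\frac{Y_j}2\ge Y_0R^{-1-\delta/2}\exp\Big(-\sum_{j=1}^nZ_j\Big).
\end{equation}
The resolvent of $L$ has a positive continuous density. So for $H^0$ we have $\tilde Y_j\gtrsim1/M$, and we fix $M$ so large that $\tilde Y_j\ge4M^{-1-\delta/2}$ for $H^0$. Now $\tilde Y_j$ is a fixed continuous function of $S_{M^j}H$. Hence we can make $\limsup_j\p(\tilde Z_j>0)$ as small as we like by choosing $\eta$ small, independently of $H$.

If the three intervals $\frac12D_{j-1}$ and $\pm[2M^j,3M^j]$ are $l$-good, then~\eqref{eq:good1} gives $T_{q_j}(\cdot,3D_j)\gtrsim l^{-\alpha}$ on $2D_j$, and then~\eqref{eq:good2} gives $\tilde Z_j\le a_l:=C_M+5\log l$. For large $j$ and all $l\le j$ we thus have $\p(\tilde Z_j>a_l)\lesssim e^{-cl}$. So almost surely $Z_j\le\tilde Z_j\le a_j$ for all large $j$, and $\limsup_j\|\tilde Z_j\wedge a_j\|_{L^2}$ is bounded by a constant that depends only on $\alpha$ and $M$. By the Cauchy--Schwarz inequality we can fix $\eta$ so that
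\[
\limsup_{j\to\infty}\E[\tilde Z_j\wedge a_j]\le\tfrac{\delta}{100}\log M .
\]
For $|h|\le M^{j-1}/2$ we have $Z_j\circ\theta_h\le\tilde Z_j$. By stationarity,
\[
\E[\Phi\cdot(Z_j\wedge a_j)]\le\E\Big[(\tilde Z_j\wedge a_j)\,M^{1-j}\int_{|h|\le M^{j-1}/2}\Phi\circ\theta_h\,dh\Big],
\]
and the average on the right tends to $1$ in $L^2$ by the ergodic theorem. Markov's inequality now shows that for large $n$ we have $\sum_{j\le n}Z_j\wedge a_j\le\frac\delta4\log R$ with probability at least $9/10$ under $\Phi\,d\p$. Since $\log Y_0$ and $\sum_j(Z_j-a_j)_+$ are almost surely finite, the claim follows from~\eqref{eq:chain}.
\end{proof}

For $\kappa\in(0,1)$ we call a medium \emph{$\kappa$-disordered} if there are $a\in\R$ and intervals $J,\hat J\subset[-1/\kappa,1/\kappa]$ of length $\kappa$ such that
\begin{equation}\label{eq:disordered}
\p\Big(\max_{J\times\hat J}K_1<a\Big)>\kappa,\qquad\p\Big(\min_{J\times\hat J}K_1>a+\kappa\Big)>\kappa .
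\end{equation}
This is an open condition on the law, and it becomes weaker as $\kappa$ decreases. Since $K_1$ is continuous and determines $H$, every medium that is not deterministic is $\kappa$-disordered for some $\kappa$.

\begin{proposition}\label{prop:unstable}
Let $\alpha>3/2$. There is $\eta>0$ such that $\limsup_{R\to\infty}\Delta(S_RH)>\eta$ for every medium $H$ that is not deterministic.
\end{proposition}

\begin{proof}
Choose $\delta>0$ with $\alpha-2\delta>3/2$, take $\eta$ and $M$ from Lemma~\ref{lem:mass}, and suppose that the claim fails for $H$. With the data from~\eqref{eq:disordered}, let $\Phi^-$ and $\Phi^+$ be the probability densities proportional to $(a-\max_{J\times\hat J}K_1)_+$ and to $(\min_{J\times\hat J}K_1-a-\kappa)_+$. By (A2) there is a coupling $H^-\le H^+$ of the two tilted laws. Then $K^+_1-K^-_1$ is non-negative everywhere, and it is at least $\kappa$ on $J\times\hat J$. For $R=M^n$ and $q=R^{-\alpha}$, formula~\eqref{eq:perturb} gives
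\[
(K^+_q-K^-_q)(x,x)\ge\frac{\kappa}{4q}\,T^-_q(x,J)\,\hat T^+_q(x,\hat J).
\]
We apply Lemma~\ref{lem:mass} to $H$ and to $\hat H$. For large $n$, with probability at least $1/2$ the right hand side is at least $\frac\kappa4R^{\alpha-2-2\delta}$ for all $|x|\le R$. Let $\Phi=\Phi^+-\Phi^-$. Summing over $x=1,\dots,R$ and using stationarity, we get
\[
\frac\kappa8R^{\alpha-1-2\delta}\le\sum_{x=1}^R\E[\Phi\,K_q(x,x)]=\E\Big[K_q(0,0)\sum_{x=1}^R\Phi\circ\theta_{-x}\Big]\le\Big\|\sum_{x=1}^R\Phi\circ\theta_{-x}\Big\|_{L^2}.
\]
The variable $\Phi$ is centered, and it is a Lipschitz function of the values of $K_1$ in two corners of $J\times\hat J$. So the right hand side is $O(R^{1/2})$ by Lemma~\ref{lem:media}(iii). This contradicts the choice of $\delta$.
\end{proof}

Our next aim is to bound the influence of a small interval from above. We write $I_r=[-r,r]$. The following deterministic lemma says that between two barriers, the expected number of returns to an interval does not depend on the drift inside of it, up to a constant factor. Its proof is in Appendix~\ref{app:compare}.

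\begin{lemma}\label{lem:compare}
Let $\Lambda\ge1$, $k\ge4$ and $q\le1/2$. Let $V$ be a drift with a left barrier of length $\Lambda$ in $[-k\Lambda,-3\Lambda]$ and a right barrier of length $\Lambda$ in $[3\Lambda,k\Lambda]$, and let $u(z)=\bE_z[\exp(-\tau_{I_{2\Lambda}})]$. Then for all drifts $V',V''$ that agree with $V$ outside of $I_{2\Lambda}$ we have
\[
U^{V'}_{q,1}u\le C(\Lambda,k)\,U^{V''}_{q,1}u\quad\text{on }\R .
\]
\end{lemma}

For an admissible drift $V$ we define
\[
O_r=\sup_{V',V''}\iint|K^{V'}_1-K^{V''}_1|\,dx\,dy,\qquad\Pi(r)=\E[O_r],
\]
where $V',V''$ run through the drifts that agree with $V$ outside of $I_{2r}$. By Fatou's lemma countably many of them suffice. The variable $O_r$ is non-decreasing in $r$ and measurable with respect to $\calO_r=\sigma(V(x):|x|\ge2r)$. If the range is at most $1$, then $\Pi(1)\lesssim1$ by~\eqref{eq:product} and~\eqref{eq:displacement}. Now let $\calG$ be a $\sigma$-field independent of $\calO_r$, and let $G$ be a bounded functional of $K_1$ that is $1$-Lipschitz for the $L^1(\R^2)$ distance. Then
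\begin{equation}\label{eq:influence}
\iint\big|\E[K_1|\calG]-\E[K_1]\big|\,dx\,dy\le\Pi(r),\qquad\big|\E[G|\calG]-\E[G]\big|\le\Pi(r).
\end{equation}
To see this, condition the bounds $\iint|K_1-\E[K_1|\calO_r]|\le O_r$ and $|G-\E[G|\calO_r]|\le O_r$ on $\calG$.

\begin{proposition}\label{prop:influence}
Let $V_n$ be admissible with ranges $\epsilon_n\to0$, and let $\Pi_n$ be the corresponding functions. Assume that $H^{V_n}\to H^*$ in law, and that there is $\kappa$ such that $S_rH^*$ is $\kappa$-disordered for all $r\in(0,1]$. Then there is an integer $k\ge4$ such that along a subsequence, with $r_j=k^{-j}$,
\[
\lim_{j\to\infty}\lim_{n\to\infty}r_j^{-1/2}\,\Pi_n(r_j)=0 .
\]
\end{proposition}

\begin{proof}
We mostly drop the index $n$. For $I=[a,b]$ let $\calG_I=\sigma(V(x):a+\epsilon\le x\le b-\epsilon)$ and
\[
f_I=\iint\big(\E[K_1|\calG_I]-\E[K_1]\big)\,dx\,dy,\qquad s(r)=\|f_{I_r}\|_{L^2}.
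\]
By~\eqref{eq:influence} we have $|f_{I_r}|\le\Pi(r)$ if $r>\epsilon$.

\textit{Step 1: The maximal influence is controlled by the typical influence.}
We claim that for every $k\ge4$, every fixed $r\le1$ and all large $n$
\begin{equation}\label{eq:recursion}
\Pi(r)\le C(\kappa,k)\,s(r)+Ce^{-ck}\,\Pi(kr).
\end{equation}
Let $\mathcal A$ be the event that both $V$ and $-V$ have a left barrier of length $r$ in $[-kr,-3r]$ and a right barrier of length $r$ in $[3r,kr]$. It belongs to $\calO_r$, it is independent of $\calO_{kr}$, and $\p(\mathcal A^c)\lesssim e^{-ck}$ by Theorem~\ref{thm:barrier}. Hence $\E[O_r\1_{\mathcal A^c}]\lesssim e^{-ck}\Pi(kr)$, and it remains to show that $\E[O_r\1_{\mathcal A}]\le C(\kappa,k)s(r)$.

We rescale so that $r$ becomes a large constant $\Lambda=\Lambda(\kappa)\ge4/\kappa$. Then $O_\Lambda$ and $f=f_{I_\Lambda}$ are defined with $K_q$ in place of $K_1$, where $q=(r/\Lambda)^\alpha\le1/2$, and both sides of the desired inequality are multiplied by the same factor. For large $n$ the rescaled medium is $\kappa$-disordered and its range is as small as we like. Let $a,J,\hat J$ be as in~\eqref{eq:disordered}.

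Let $\mathcal E$ be the event that $N_V(J)\le n_0$, that $N_{-V}(\hat J)\le n_0$, and that from every point of $J$ the process leaves $I_{\Lambda/2}$ before an independent standard exponential time with probability at most $\kappa/5$. It depends only on $V|_{I_{\Lambda/2}}$. By Lemma~\ref{lem:good}, \eqref{eq:displacement} and monotonicity in the starting point, we can fix $\Lambda$ and $n_0$, depending only on $\kappa$, so that $\p(\mathcal E^c)\le\kappa/10$. On $\mathcal E$, changing the drift outside of $I_{\Lambda/2}$ changes $K_1$ on $J\times\R$ by at most $\kappa/5$. Let $\chi\in C^\infty_c(I_{3\Lambda/4},[0,1])$ be equal to $1$ on $I_{\Lambda/2}$, and let
\[
\mathcal B^-=\Big\{\max_{J\times\hat J}K^{\chi V}_1<a+\tfrac15\kappa\Big\},\qquad\mathcal B^+=\Big\{\min_{J\times\hat J}K^{\chi V}_1>a+\tfrac45\kappa\Big\}.
\]
These events belong to $\calG_{I_\Lambda}$ and have probability at least $9\kappa/10$. The first is decreasing and the second is increasing in $V$. By (A2) there is a coupling $V^-\le V^+$ of the laws $\p(\cdot|\mathcal B^-)$ and $\p(\cdot|\mathcal B^+)$. Outside of $I_{2\Lambda}$ both drifts have the law of $V$, and since they are ordered they coincide there. Given this common exterior part, each of them lies in $\mathcal E$ with probability at least $8/9$.

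Suppose that both lie in $\mathcal E$ and that the exterior part lies in $\mathcal A$. In the rest of this step, constants may depend on $\kappa$ and $k$. We have $K^+_1-K^-_1\ge\kappa/5$ on $J\times\hat J$. The barriers give $T^-_1(\cdot,I_{k\Lambda})\gtrsim1$ on $I_{2\Lambda}$, so by~\eqref{eq:good2} also $T^-_1(\cdot,J)\gtrsim1$ on $I_{2\Lambda}$. With $u$ as in Lemma~\ref{lem:compare}, the strong Markov property then gives $T^-_1(\cdot,J)\gtrsim u$ on $\R$. By~\eqref{eq:resolvent},
\[
U^-_{q,1}(\cdot,J)\ge\tfrac12T^-_q(\cdot,J)\gtrsim U^-_{q,1}u,
\]
and in the same way $\hat U^+_{q,1}(\cdot,\hat J)\gtrsim\hat U^+_{q,1}\hat u$. Let $V',V''$ be arbitrary drifts with the same exterior part. Lemma~\ref{lem:perturb} and Lemma~\ref{lem:compare} yield
\[
|K'_q-K''_q|(x,y)\le\tfrac1q\,U''_{q,1}u(x)\,\hat U'_{q,1}\hat u(y)\lesssim\tfrac1q\,U^-_{q,1}(x,J)\,\hat U^+_{q,1}(y,\hat J)\lesssim(K^+_q-K^-_q)(x,y).
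\]
So $O_\Lambda\lesssim\iint(K^+_q-K^-_q)$ in this situation, while $K^+_q\ge K^-_q$ always holds. Taking expectations,
\[
\tfrac79\,\E[O_\Lambda\1_{\mathcal A}]\lesssim\E\iint(K^+_q-K^-_q)=\E[f|\mathcal B^+]-\E[f|\mathcal B^-]\lesssim\|f\|_{L^2}.
\]
This proves~\eqref{eq:recursion}.

\textit{Step 2: A bounded variable is not additive.}
Fix $k$ so that $Ce^{-ck}\sqrt k\le1/2$ in~\eqref{eq:recursion}. Since $s_n(r_j)\le\Pi_n(r_j)\le\Pi_n(1)\lesssim1$, we can pass to a subsequence along which the limits $\sigma_j=\lim_nr_j^{-1/2}s_n(r_j)$ and $\pi_j=\lim_nr_j^{-1/2}\Pi_n(r_j)$ exist for all $j\ge0$. Then
\begin{equation}\label{eq:pi}
\pi_j\le C(\kappa,k)\,\sigma_j+\tfrac12\pi_{j-1},
\end{equation}
and it suffices to show that $\sigma_j\to0$.

For $1\le m\le j$ we divide $I=I_{r_{j-m}}$ into $k^m$ intervals $I^i$ of length $2r_j$. The variables $f_{I^i}=\E[f_I|\calG_{I^i}]$ are centered, independent and identically distributed. Their sum $\ell$ is orthogonal to $f_I-\ell$, so
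\begin{equation}\label{eq:pythagoras}
s(r_{j-m})^2=\|\ell\|_{L^2}^2+\|f_I-\ell\|_{L^2}^2,\qquad\|\ell\|_{L^2}^2=k^ms(r_j)^2 .
\end{equation}
Thus $\sigma_j$ decreases to a limit $\sigma_\infty$, and by~\eqref{eq:pi} the sequence $(\pi_j)$ is bounded. Suppose that $\sigma_\infty>0$, and let $B=2\sup_j\pi_j/\sigma_\infty$. For large $n$ we then have $|f_{I^i}|\le B\|f_{I^i}\|_{L^2}$ and $|f_I|\le B\|\ell\|_{L^2}$. By the first bound and the Berry--Esseen theorem there are $m$ and $\beta>0$, depending only on $B$, such that $\p(\ell\ge(B+1)\|\ell\|_{L^2})\ge\beta$. By the second bound, $\|f_I-\ell\|_{L^2}^2\ge\beta\|\ell\|_{L^2}^2$. Now~\eqref{eq:pythagoras} gives $\sigma_{j-m}^2\ge(1+\beta)\sigma_j^2$ for all $j\ge m$, which is impossible if $\sigma_\infty>0$.
\end{proof}

The last ingredient says that a limit medium can be reassembled from its pieces. It holds for all $\alpha\in(1,2)$, and we prove it in Appendix~\ref{app:noise}.

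\begin{lemma}\label{lem:noise}
Under the law of any limit medium, $(\F_{a,b})$ and $(\theta_h)$ form a noise.
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Tightness and 1.) follow from Proposition~\ref{prop:tight} and~\eqref{eq:pathconv}. Let $\mathfrak L$ be the set of laws of all limit points. It is compact, it is invariant under all $S_r$, $r>0$, and it consists of laws of limit media.

\textit{Step 1: The limits are random.}
We use a last exit argument that is known in dynamical systems as the Butler--McGehee lemma. Suppose that $H^*$ is deterministic. Then $H^*=H^0$ by Lemma~\ref{lem:media}(iv), so the continuous function $g(R)=\Delta(S_RH)$ satisfies $g(R_n)\to0$. On the other hand $\limsup_{R\to\infty}g(R)>\eta$ by Proposition~\ref{prop:unstable}. Hence $R'_n=\sup\{R\le R_n:g(R)\ge\eta\}$ tends to infinity, and for large $n$ we have $g(R'_n)=\eta$ and $g\le\eta$ on $[R'_n,R_n]$. Since $S_rH^0=H^0$, we have $g(rR_n)\to0$ locally uniformly in $r>0$, and therefore $R_n/R'_n\to\infty$. So a limit point $H'$ of $S_{R'_n}H$ satisfies $\Delta(H')=\eta$ and $\Delta(S_RH')\le\eta$ for all $R\ge1$. By Proposition~\ref{prop:unstable} it is deterministic, hence equal to $H^0$. This contradicts $\Delta(H')=\eta$ and proves 2.).

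Since $\mathfrak L$ is compact and~\eqref{eq:disordered} is an open condition, there is even one $\kappa$ such that all elements of $\mathfrak L$ are $\kappa$-disordered. In particular, Proposition~\ref{prop:influence} applies to $H^*$.

\textit{Step 2: Singularity.}
Letting $\delta\to0$ in~\eqref{eq:onejump}, we see that it suffices to show that $\rho=\int T^*_1(z,\cdot)dz$ is almost surely singular. This is a stationary random measure with mean Lebesgue measure. Suppose that its absolutely continuous part is non-zero with positive probability. By Lebesgue's differentiation theorem, Fubini's theorem and stationarity, there is an event of probability $p_0>0$ on which the distribution function of $\rho$ has a derivative $D\in(0,\infty)$ in $0$. On this event, the distribution function of $\rho_r=\rho(r\,\cdot)/(Dr)$ converges locally uniformly to that of Lebesgue measure as $r\to0$.

Let $T^r_1$ be the kernel of $S_rH^*$. Equation~\eqref{eq:resolvent} with $q=1$ and $p=r^{-\alpha}$ gives $\rho_r\ge(1-r^\alpha)\rho_rT^r_1$. For a bounded interval $B$, the function $T^r_1(\cdot,B)$ is the difference of two monotone functions with values in $[0,1]$. After an integration by parts, we obtain on our event that
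\[
\limsup_{r\to0}\int_{-l}^lT^r_1(z,B)\,dz\le|B|\qquad\text{for all }l\text{ and }B.
\]
Let $H'$ be a limit in law of $S_rH^*$ along a sequence $r\to0$. Its law is in $\mathfrak L$. If $(B_i)$ enumerates the rational intervals, then the sets $\{\int_{-l}^lT_1(z,B_i)dz\le|B_i|+1/l\text{ for all }i\le l\}$ are closed and decreasing in $l$. So by the portmanteau theorem, the measure $\rho'$ of $H'$ is dominated by Lebesgue measure with probability at least $p_0$. By ergodicity this holds almost surely, and comparing means shows that $\rho'$ is equal to Lebesgue measure.

Now consider $Z(y)=\int(K'_1(x,y)-\1_{x>y})dx$. By~\eqref{eq:displacement} the integral converges absolutely in $L^1(\p)$. For $y<y'$ we have $Z(y)-Z(y')=\rho'((y,y'])-(y'-y)=0$. So $Z(0)$ is shift invariant and thus constant, and for every $x'$
\[
0=\Cov(Z(0),K'_1(x',0))=\int\Cov(K'_1(x,0),K'_1(x',0))\,dx .
\]
The integrand is continuous, and it is non-negative by association. Hence $\Var(K'_1(x',0))=0$ for all $x'$, and by stationarity $H'$ is deterministic. This contradicts Step~1 and proves 3.).

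\textit{Step 3: Blackness.}
By Lemma~\ref{lem:noise} and Step~1 we have a non-trivial noise. Choose admissible $V_n$ with ranges tending to $0$ such that $H^{V_n}\to H^*$ and such that the conclusion of Proposition~\ref{prop:influence} holds. Let $G$ be a bounded Lipschitz function of finitely many integrals $\iint\psi K_1$ with $\psi\in C_c(\R^2)$. Such $G$ are dense in $L^2$. Let $I$ be an open interval of length $2r_j$, and let $\Phi$ be a bounded continuous function of finitely many of the generators of $\F_I$. By~\eqref{eq:pathconv} it is continuous on $\calH$, and $\Phi(H^{V_n})$ depends only on $V_n|_I$. So~\eqref{eq:influence} and stationarity give $|\Cov(G,\Phi)|\le C_G\lim_n\Pi_n(r_j)\|\Phi\|_{L^2}$ under the law of $H^*$. These $\Phi$ are dense in $L^2(\F_I)$, and hence
\[
\Var(\E[G|\F_I])=o(r_j)\quad\text{as }j\to\infty,\text{ uniformly in the position of }I.
\]
Let $Y$ be linear, so in particular centered, and let $l\in\N$. We divide $(-l,l)$ into $l/r_j$ intervals $I^i$ of length $2r_j$. Then $\E[Y|\F_{-l,l}]$ is the orthogonal sum of the variables $\E[Y|\F_{I^i}]$, and
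\[
\big|\E\big[G\,\E[Y|\F_{-l,l}]\big]\big|\le\|Y\|_{L^2}\Big(\sum_i\Var(\E[G|\F_{I^i}])\Big)^{1/2}\longrightarrow0\quad\text{as }j\to\infty.
\]
So $\E[Y|\F_{-l,l}]=0$ for all $l$, and $Y=0$.
\end{proof}

\section{Brox diffusion with L\'evy noise}\label{sec:brox}

Let $\xi=\dot W$ be a white noise on $\R$. We fix $0\le\phi\in C^\infty_c((-1/2,1/2))$ with integral $1$ and set $\xi_\epsilon=\xi*\phi_\epsilon$, where $\phi_\epsilon=\epsilon^{-1}\phi(\cdot/\epsilon)$. Then $\xi_\epsilon$ is admissible with range $\epsilon$. To apply Theorem~\ref{thm:main} to $\xi$ itself, we have to pass from the periodic construction of~\cite{KP} to the whole line, and to check that the result is not deterministic.

We use two results from~\cite{KP}, numbered as in the first arXiv version. Let $\alpha>7/4$, $\beta\in(\frac{2-2\alpha}3,-\frac12)$ and $T>0$. The \emph{enhancement} of $V\in C^\infty_b$ is the pair $(V,J^T(\partial_xV)\odot V)$, where $J^Tv(t)=\int_t^TP^0_{s-t}v\,ds$ and $\odot$ is the resonant product. It is measured in the norm of $C_T\mathscr C^\beta\times C_T\mathscr C^{2\beta+\alpha-1}$, where $\mathscr C^\beta$ denotes the H\"older--Besov space.
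\begin{enumerate}
\item[(K1)] For $f\in C^\infty_b$, the solution $P^V_Tf\in C_b$ of the Kolmogorov backward equation extends to a continuous function on the closure of the set of enhancements \cite[Theorems~3.8 and~3.10]{KP}.
\item[(K2)] For a periodic white noise, the enhancements of its smooth approximations converge in probability \cite[Lemma~5.1]{KP}.
\end{enumerate}
The second result is stated there for period $1$ and a Fourier cutoff. Its proof is by dominated convergence for the kernel in the second chaos, and it applies in the same way to other periods and to the bounded multipliers $\hat\phi(\epsilon\,\cdot)$. The expectation of the resonant product vanishes, because the symbol of $J^T\partial_x$ is odd.

\begin{lemma}\label{lem:brox}
Let $\alpha\in(7/4,2)$. As $\epsilon\to0$, $H^{\xi_\epsilon}$ converges in probability to a limit medium $H^\xi$, which is not deterministic.
\end{lemma}

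\begin{proof}
Let $\xi^N$ be the $2N$-periodic extension of $\xi|_{[-N,N]}$. For $\epsilon\le1$, the drifts $\xi^N_\epsilon$ and $\xi_\epsilon$ agree on $I_{N-1}$. So for fixed $f\in C^\infty_c$, $T$ and $x$, the estimate~\eqref{eq:displacement} gives
\[
\sup_{\epsilon\le1}\E\big|P^{\xi_\epsilon}_Tf(x)-P^{\xi^N_\epsilon}_Tf(x)\big|=O(N^{-\alpha}).
\]
By (K1) and (K2) the periodic term converges in probability as $\epsilon\to0$, and hence so does $P^{\xi_\epsilon}_Tf(x)$. Together with the tightness from Proposition~\ref{prop:tight}, this proves the convergence.

Suppose that $H^\xi$ is deterministic, so that $H^\xi=H^0$. Since $S_RH^{\xi_\epsilon}$ has the law of $H^{\lambda\xi_{\epsilon/R}}$ with $\lambda=R^{\alpha-3/2}$, we get $H^{\lambda\xi_\epsilon}\to H^0$ in probability for every $\lambda>0$. By the Cameron--Martin theorem the same is true for the drifts $(\lambda\xi+h)*\phi_\epsilon$ with $h\in C^\infty_c$. Let $v_{\lambda,N}$ be the limit as $\epsilon\to0$ of $P_Tf(0)$ for the drift $(\lambda\xi^N+h)*\phi_\epsilon$. Comparing the two drifts on $I_{N-1}$ and using~\eqref{eq:pathconv}, we obtain
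\[
|v_{\lambda,N}-P^0_Tf(0)|\le2\|f\|_\infty\,\bP^0_0\Big(\sup_{s\le T}|X_s|\ge N-1\Big).
\]
The limiting enhancement of $\lambda\xi^N+h$ is a quadratic polynomial in $\lambda$, so by (K1) we have $v_{\lambda,N}\to P^h_Tf(0)$ as $\lambda\to0$. Letting then $N\to\infty$, we find $P^h_Tf(0)=P^0_Tf(0)$ for all $T$. Differentiating in $T=0$ gives $h(0)f'(0)=0$ for all $h$ and $f$, which is absurd.
\end{proof}

The process with transition function $H^\xi$ is the Brox diffusion with L\'evy noise on the line. The proof shows that it is the limit of the diffusions of~\cite{KP} as the period tends to infinity. In the next theorem we write $H(\xi)$ to indicate the dependence on the noise, and $W_R=R^{-1/2}W(R\,\cdot)$.

\begin{theorem}\label{thm:brox}
Let $\alpha\in(7/4,2)$ and $H(\xi)=H^\xi$, or let $\alpha\in(3/2,2)$ and $H(\xi)=H^{\lambda\xi_\epsilon}$ for some $\lambda,\epsilon>0$. Then all conclusions of Theorem~\ref{thm:main} hold for $H(\xi)$. Moreover, let $\xi'=\varrho\xi+\sqrt{1-\varrho^2}\,\tilde\xi$, where $\varrho\in(0,1)$ and $\tilde\xi$ is an independent white noise. Then in every limit in law of
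\[
\big(S_RH(\xi),\,S_RH(\xi'),\,W_R\big)
\]
along a sequence $R\to\infty$, the three components are independent.
\end{theorem}

\begin{proof}
By Lemma~\ref{lem:brox} only the last claim needs a proof. We rescale the noises, and in the first case we approximate $H^\xi$ by $H^{\xi_\epsilon}$ with $\epsilon$ tending to $0$ fast enough. It then suffices to consider a convergent sequence $(H^{V_n},H^{V'_n},W)$, where $V_n=\xi*\varphi_n$ and $V'_n=\xi'*\varphi_n$, where the supports of the functions $\varphi_n\ge0$ shrink to a point, and where $H^{V_n}$ tends to a scaling limit $H^*$. We may assume that the conclusion of Proposition~\ref{prop:influence} holds. By (A1), the values of $K_1$ and $K'_1$ and the increments of $W$ form an associated family, also in the limit. By (A3) it is enough to show that the covariances between the three groups vanish in the limit. By continuity we may replace the values of $K_1$ by the averages $F=\iint\psi K_1$, where $0\le\psi\le1$ is supported in a square $[-l,l]^2$.

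Let $\nu_n(B)=\int\Cov(K_1(0,y),\xi(B))dy$, which defines a non-negative measure. By stationarity and by~\eqref{eq:influence} with $\calG=\sigma(\xi(I_r))$, we have for fixed $r$ and large $n$
\[
2r\,\nu_n(\R)=\iint\Cov(K_1(x,y),\xi(I_r))\,dx\,dy\le\sqrt{2r}\,\Pi_n(r).
\]
So $\nu_n(\R)\to0$ by Proposition~\ref{prop:influence}. Let $a_n\ge0$ be the kernel of the first chaos component of $F$. For all intervals $B$,
\[
\int_Ba_n\le\int_{-l}^l\nu_n(B-x)\,dx\le\nu_n(\R)\min(|B|,2l).
\]
Hence $\|a_n\|_{L^2}^2\le\|a_n\|_{L^\infty}\|a_n\|_{L^1}\le2l\,\nu_n(\R)^2\to0$. This shows that the covariances of $F(\xi)$ and $F(\xi')$ with the increments of $W$ tend to $0$.

The remaining step is the Gaussian form~\cite{KMS} of the theorem of Benjamini, Kalai and Schramm~\cite{BKS}, and we recall the standard argument. Let $Q_\vartheta$ be the operator that multiplies the $k$-th chaos by $\vartheta^k$, let $\vartheta=\varrho^{1/4}$, and let $G_z=D_zQ_\vartheta F$, where $D$ is the Malliavin derivative. Since $F$ is non-decreasing in $\xi$ we have $G_z\ge0$, so $\|G_z\|_{L^1(\p)}=\vartheta a_n(z)$. Also, $\int\|G_z\|^2_{L^2(\p)}dz\le C_\vartheta\Var(F)\le C_{\vartheta,l}$. The Poincar\'e inequality, hypercontractivity and H\"older's inequality give, with $\gamma=2/(1+\vartheta^2)-1>0$,
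\[
\Var(Q_{\sqrt\varrho}F)\le\int\|Q_\vartheta G_z\|_{L^2}^2dz\le\int\|G_z\|_{L^{1+\vartheta^2}}^2dz\le\int\|G_z\|_{L^1}^{2\gamma}\|G_z\|_{L^2}^{2-2\gamma}dz\le C_{\vartheta,l}^{1-\gamma}\|a_n\|_{L^2}^{2\gamma}.
\]
For two such functionals $F,\tilde F$ we obtain $\Cov(F(\xi),\tilde F(\xi'))=\Cov(Q_{\sqrt\varrho}F,Q_{\sqrt\varrho}\tilde F)\to0$.
\end{proof}

\begin{remark}
The limit differs from the stable process even after averaging over the medium. By Theorem~\ref{thm:main} the occupation measure of the limit process is almost surely singular, while for $\alpha>1$ the process $L$ has local times. So the two laws on path space are mutually singular.
\end{remark}

\begin{remark}
The condition $\alpha>7/4$ enters only through Lemma~\ref{lem:brox}. For $\alpha\in(3/2,7/4]$ the family $(H^{\xi_\epsilon})$ is still tight by Proposition~\ref{prop:tight}, and Theorem~\ref{thm:main} applies to each of its limit points other than $H^0$. We expect that for every $\alpha\in(3/2,2)$ the scaling limit is unique in law and the same for all admissible $V\neq0$, but our arguments do not show this.
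\end{remark}

\appendix
\section{Appendix}

\subsection{Comparison of return times}\label{app:compare}

\begin{proof}[Proof of Lemma~\ref{lem:compare}]
Write $I=I_{2\Lambda}$, $\tau=\tau_I$ and $\Lambda'=k\Lambda$. Constants may depend on $\Lambda'$. We work with an arbitrary drift that agrees with $V$ outside of $I$. The functions $u$, $h(z)=\bE_z[e^{-q\tau}]$ and $v=1-h$ do not depend on this choice, and neither does the number
\[
\bar v=q+\int_{|w|>\Lambda'}v(w)|w|^{-1-\alpha}dw .
\]
Let $\psi=h-(1-q)T_1h$. By~\eqref{eq:resolvent} we have $U_{q,1}\psi=qh$. The Markov property gives $(1-q)\bE_z\int_0^\tau e^{-s}h(X_s)ds=h(z)-u(z)$, and therefore
\begin{equation}\label{eq:psi}
\psi(z)=\bE_z[e^{-\tau}\psi(X_\tau)],\qquad z\in\R.
\end{equation}
We will show that $\psi\asymp\bar v$ on $I$. Then $\psi\asymp\bar vu$ on $\R$, so $U_{q,1}u\asymp qh/\bar v$. The right hand side does not depend on the drift in $I$, and this proves the lemma.

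Consider the function $g=v+\psi=T_1(q+(1-q)v)$. On $I$ we have $\psi=g\ge q$, and hence $0\le\psi\le\sup_I\psi$ on $\R$ by~\eqref{eq:psi}. For every stopping time $\sigma$,
\begin{equation}\label{eq:g}
g(z)=\bE_z\int_0^\sigma e^{-s}\big(q+(1-q)v(X_s)\big)ds+\bE_z[e^{-\sigma}g(X_\sigma)].
\end{equation}

\textit{Lower bound.} Let $\sigma$ be the exit time from $[-\Lambda',\Lambda']$ and let $z\in I$. Because of the barriers we have $\bE_z[e^{-\sigma}]\le1-c$ for some $c>0$. So~\eqref{eq:g} and the compensation formula give
\[
\psi(z)\ge\bE_z[e^{-\sigma}v(X_\sigma)]\ge\bE_z\int_0^\sigma e^{-s}\int_{|w|>\Lambda'}\frac{v(w)}{|w-X_s|^{1+\alpha}}\,dw\,ds\gtrsim\bar v-q .
\]
Together with $\psi(z)\ge q$, this shows that $\psi\gtrsim\bar v$ on $I$.

\textit{Upper bound.} We have $\int_{\Lambda'}^{\Lambda'+2}v\lesssim\bar v$. By Markov's inequality and the Hardy--Littlewood maximal inequality, there is $b\in(\Lambda',\Lambda'+1)$ with
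\[
v(b)+\sup_{0<l\le1}\frac1l\int_b^{b+l}v\lesssim\bar v .
\]
We choose $a\in(-\Lambda'-1,-\Lambda')$ in the symmetric way, and now let $\sigma$ be the exit time from $(a,b)$ and $z\in(a,b)$. Every jump larger than $b-a$ causes an exit, so $\bE_z[\sigma]\lesssim1$. On $(b,\infty)$, the law of $X_\sigma$ has the density $w\mapsto\bE_z\int_0^\sigma|w-X_s|^{-1-\alpha}ds$. For $w\ge b+1$ this density is $\lesssim|w|^{-1-\alpha}$. On $(b,b+1]$ it is decreasing with integral at most $1$, so it is a mixture, with total weight at most $1$, of the uniform densities on the intervals $(b,b+l]$. The same holds to the left of $a$, and we conclude that $\bE_z[v(X_\sigma)]\lesssim\bar v$.

Since $h(z)\ge\bE_z[e^{-q\sigma}h(X_\sigma)]$, it follows that $v(z)\le q\bE_z[\sigma]+\bE_z[v(X_\sigma)]\lesssim\bar v$ on $(a,b)$. For $z\in I$ we now obtain from~\eqref{eq:g}
\[
\psi(z)\le C\bar v+\bE_z[e^{-\sigma}]\sup_I\psi\le C\bar v+(1-c)\sup_I\psi .
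\]
Hence $\sup_I\psi\lesssim\bar v$.
\end{proof}

\subsection{Gluing of limit media}\label{app:noise}

\begin{proof}[Proof of Lemma~\ref{lem:noise}]
The covariance under shifts is clear. Letting $\zeta\uparrow1$ in~\eqref{eq:local} shows that the $\F_{a,b}$ together generate the whole $\sigma$-field. The functionals~\eqref{eq:local} are continuous on $\calH$ by~\eqref{eq:pathconv}, and for $H^V$ they only depend on $V$ in a compact subinterval of $(a,b)$. So the $\sigma$-fields of disjoint open intervals are independent.

Let $Z$ be a finite set, and let $\calG$ be generated by the $\sigma$-fields of the components of $\R\setminus Z$. We show that $H$ is $\calG$-measurable. For $Z=\{a,b,c\}$ this implies $\F_{a,c}=\F_{a,b}\vee\F_{b,c}$, because $\F_{a,c}$ is independent of $\F_{-\infty,a}\vee\F_{c,\infty}$.

Let $H'$ be a copy of $H$ that is conditionally independent of $H$ given $\calG$, with the same conditional law. We have to show that $H'=H$. Let $\zeta$ in~\eqref{eq:local} increase to the indicator function of a component. Since Feller processes are quasi-left-continuous, we see that the processes of $H$ and $H'$, killed on leaving this component, have the same laws. A component is left either continuously through a point of $Z$ or by a jump, and by the compensation formula the joint law of the killed path and of this jump is determined by the law of the killed path. By quasi-left-continuity, changes of component can accumulate in finite time only at a visit of $Z$. So by the strong Markov property, the processes of $H$ and $H'$ stopped at $\tau_Z$ have the same laws. The same is true for the duals.

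Let $r<1$ and $p=r^{-\alpha}$. With $u,\hat u$ as in~\eqref{eq:product}, Lemma~\ref{lem:perturb} gives
\begin{equation}\label{eq:glue}
\iint|K'_1-K_1|\,dx\,dy\le r^{-\alpha}\int U_{1,p}u\,dx\int\hat U'_{1,p}\hat u\,dy .
\end{equation}
Let $B$ be the $r$-neighborhood of $Z$. The strong Markov property gives $T_p(\cdot,B)\ge u\min_ZT_p(\cdot,B)$, so by~\eqref{eq:resolvent}
\[
\int U_{1,p}u\,dx\le\frac{\rho(B)}{\min_ZT_p(\cdot,B)} .
\]
We have $\E[\rho(B)]\le2r|Z|$. By~\eqref{eq:good1} and Lemma~\ref{lem:media}(ii), the denominator is bounded away from $0$ in probability, uniformly in $r$. The same bounds hold for the dual of $H'$. So the right hand side of~\eqref{eq:glue} is $O(r^{2-\alpha})$ in probability. Letting $r\to0$ gives $K'_1=K_1$, and hence $H'=H$.
\end{proof}

\end{document}
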